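\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[letterpaper]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\bK}{\mathbf K}
\newcommand{\one}{\mathbf 1}
\newcommand{\tv}{{\textsc{tv}}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}

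\begin{document}

\title{A smooth phase for convex KPZ growth in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The theory of Kardar, Parisi and Zhang predicts that a randomly growing surface over a substrate of dimension $d\ge3$ has a smooth phase: when the noise is weak, the non-linearity is irrelevant and the height fluctuations stay bounded for all time. This is known for the models that the Cole--Hopf transformation turns into directed polymers. We prove it for lattice growth models with a general symmetric, uniformly convex driving function and bounded i.i.d.\ noise. We also show that the variance of spatial averages decays with the Edwards--Wilkinson exponent, up to an error that vanishes with the noise. The proof is based on a random walk that runs backwards in time through the growing surface.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
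\tableofcontents

\section{Introduction}
A surface that grows by random local deposition is subject to three effects: smoothing, a growth speed that depends on the slope, and noise. The standard continuum description is
\begin{equation}\label{eq:HJ}
\partial_t h=\Delta h+H(\nabla h)+\epsilon\,\xi\,,\qquad x\in\R^d\,.
\end{equation}
The choice $H=0$ gives the Edwards--Wilkinson (EW) equation, and $H(p)=\lambda|p|^2$ gives the equation of Kardar, Parisi and Zhang (KPZ)~\cite{KPZ}. A basic prediction of~\cite{KPZ} is that dimension two is critical. For $d\ge3$, a weak non-linearity should disappear at large scales. There should therefore be a \emph{smooth phase} at small $\epsilon$, in which the height has fluctuations of order one uniformly in time, and its spatial averages scale like those of the Gaussian free field.

The argument behind this prediction is power counting, and it does not depend on the form of $H$. The rigorous theory does. When $H$ is quadratic, $e^{\lambda h}$ solves a linear equation and is the partition function of a directed polymer, whose second moment can be computed. This is the origin of the weak disorder theory of Imbrie and Spencer~\cite{IS} and Bolthausen~\cite{Bolthausen}. For other convex $H$ there is no such transformation, no reversibility, and no formula for an invariant measure. See Bakhtin and Khanin~\cite{BaKh} for the conjectural picture in that generality.

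In this paper we prove that the smooth phase exists for lattice versions of~\eqref{eq:HJ} with a general uniformly convex non-linearity. Our starting point is the backwards-in-time random walk with which Ganguly and Gheissari~\cite{GG} analyzed the Glauber dynamics of the lattice free field.

\subsection{Main result}
Let $d\ge3$ and $\cA=\{0,\pm e_1,\dots,\pm e_d\}$. Let $(\xi_t(x))_{t\ge1,x\in\Z^d}$ be i.i.d.\ random variables with values in $[-1,1]$. Given a \emph{driving function} $\phi:\R^{\cA}\to\R$ and $\epsilon>0$, the surface evolves from $h_0\equiv0$ by
\begin{equation}\label{eq:model}
h_t(x)=\phi\big((h_{t-1}(x+a))_{a\in\cA}\big)+\epsilon\,\xi_t(x)\,.
\end{equation}

\begin{assumption}\label{ass}
The function $\phi$ is $C^2$, $\phi(0)=0$, and the following hold.
\begin{enumerate}[(i)]
\item $\phi(u+c)=\phi(u)+c$ for constants $c$, and $\pi_a(u):=\partial_a\phi(u)>0$ for all $a$ and $u$. Thus $\pi(u)$ is a probability measure on $\cA$.
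\item $\phi$ is invariant under permutations and reflections of the coordinate axes of $\Z^d$.
\item There is $\Lambda\ge1$ such that for all $u,w\in\R^\cA$,
\[
\Lambda^{-1}\var_{\pi(u)}(w)\le \nabla^2\phi(u)[w,w]\le\Lambda\var_{\pi(u)}(w)\,.
\]
\end{enumerate}
\end{assumption}

Condition (iii) is the lattice form of $\Lambda^{-1}\le\nabla^2H\le\Lambda$. The constant $\Lambda$ may be arbitrarily large. Assumption~\ref{ass} is in force throughout the paper.

\begin{theorem}\label{thm:main}
There are $\epsilon_0,C>0$, depending only on $d$ and $\phi$, such that for every $\epsilon\le\epsilon_0$ there is a speed $v\in\R$ with
\begin{equation}\label{eq:main}
\sup_{t\ge0,\ x\in\Z^d}\E\exp\Big(\frac{|h_t(x)-vt|}{C\epsilon}\Big)\le2\,.
\end{equation}
Moreover, the Markov chain $(h_t-vt)_{t\ge 0}$ has a translation-invariant stationary distribution on $\R^{\Z^d}$, under which the heights satisfy the same bound.
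\end{theorem}

Our second result identifies the scaling exponents of this phase, up to a small error. Write $\B(x,R)=\{y\in\Z^d:\|y-x\|_\infty\le R\}$. Let $P_{s,t}(x,y)=\partial h_t(x)/\partial h_s(y)$ be the response of the surface at $(x,t)$ to a perturbation at $(y,s)$.

\begin{theorem}\label{thm:exponents}
For every $\theta>0$ there are $\epsilon_0,c,C>0$, depending only on $d,\phi,\theta$, such that the following hold for $\epsilon\le\epsilon_0$.
\begin{enumerate}[(a)]
\item For all integers $R\ge1$ and $t\ge R^2$,
\[
c\,\epsilon^2\var(\xi_1(0))\,R^{2-d-\theta}\le\var\Big(\frac1{|\B(0,R)|}\sum_{x\in\B(0,R)}h_t(x)\Big)\le C\epsilon^2R^{2-d+\theta}\,.
\]
\item For all $0\le s<t$, with $T=t-s$,
\[
\E\max_yP_{s,t}(0,y)\le CT^{-d/2+\theta}\qquad\mbox{and}\qquad\E\sum_{y\notin\B(0,T^{1/2+\theta})}P_{s,t}(0,y)\le Ce^{-T^c}\,.
\]
\end{enumerate}
\end{theorem}

For comparison, the average of the Gaussian free field over $\B(0,R)$ has variance of order $R^{2-d}$, and in the EW equation the response is the heat kernel.

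\begin{remark}\label{rem:examples}
The directed polymer is the case $\phi(u)=\beta^{-1}\log\sum_ap_ae^{\beta u_a}$, for which (iii) holds with Hessian exactly $\beta\var_{\pi(u)}$. An explicit example that the Cole--Hopf transformation does not linearize is
\[
\phi(u)=\frac1{\beta_1}\log\bigg[\frac1{d+1}\Big(e^{\beta_1u_0}+\sum_{i=1}^d\Big(\frac{e^{\beta_2u_{e_i}}+e^{\beta_2u_{-e_i}}}2\Big)^{\beta_1/\beta_2}\Big)\bigg]\,,\qquad\beta_1\ne\beta_2\,,
\]
with $\beta_1,\beta_2>0$. Here (iii) follows from the law of total variance.

More generally, let $\mathcal L(\nu)$ be a positive multiple of $\sum_a\nu_a\log\nu_a$ plus any smooth, convex, lattice-symmetric function on the closed simplex of probability vectors. Then $\phi(u)=\max_\nu\{\nu(u)-\mathcal L(\nu)\}+\min\mathcal L$ satisfies Assumption~\ref{ass}, because its Hessian is inverse to that of $\mathcal L$. This family realizes every symmetric Hessian at $u=0$ that is positive definite modulo constants. Concave driving functions are covered by replacing $h$ with $-h$.
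\end{remark}

\subsection{Related work}
For directed polymers in $d\ge3$, the weak disorder phase is understood in detail; see~\cite{IS,Bolthausen} and the monograph~\cite{Comets}. Gaussian fluctuations of the height were proved for the mollified KPZ equation in~\cite{MU,DGRZ,CNN} and for the lattice polymer in~\cite{LZ}. These results are sharper than Theorem~\ref{thm:exponents}, but all of them go through the Cole--Hopf transformation. Unterberger~\cite{Unterberger} developed PDE estimates for more general convex deposition rates, with a view to a multi-scale analysis in $d\ge3$.

Two other kinds of structure have been used to reach Gaussian behavior in non-linear models. One is an explicit Gaussian invariant measure, as for the stochastic Burgers equation in~\cite{CGT}. The other is reversibility, as for the $\nabla\varphi$ models, where the Helffer--Sj\"ostrand representation produces a random walk among symmetric conductances; see~\cite{NS}, and~\cite{BCS} for recent work on non-convex potentials. Neither structure is available for~\eqref{eq:model}.

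Models of the form~\eqref{eq:model} with a general monotone $\phi$ were studied by Chatterjee~\cite{Chatterjee}. For Gaussian noise, he expressed the derivatives of the height through a backwards random walk and deduced that the variance grows at most linearly in $t$. For certain models he improved this to $t/\log t$. In $d=1$, general non-linearities are known to lead to the KPZ equation under weak-noise scaling~\cite{HQ,AC}. We know of no earlier proof of bounded fluctuations, in any dimension, for a model satisfying Assumption~\ref{ass} other than the polymer.

\subsection{Idea of the proof}
\subsubsection{A backwards-in-time random walk}
In~\cite{GG} (see also~\cite{FN}), one freezes the update times of a linear dynamics and writes the height as an average over a random walk running backwards in time. Covariances become intersection counts of two such walks. We freeze the noise and use the non-linear version of this walk from~\cite{Chatterjee}, whose steps have law $\pi$ evaluated along the surface. Its transition kernel is $P_{s,t}$, and the variance of the height is at most a constant times $\epsilon^2\sum_s\E\max_yP_{s,t}(x,y)$. If the walk is close to diffusive, this sum is bounded for $d\ge3$.

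The difficulty is that the environment of the walk is now the surface itself, which has long memory and an unknown law. The exact formula of the linear case is also lost. In its place, convexity gives two inequalities: the effect of any perturbation lies between two exponential averages of that perturbation over the walk (Theorem~\ref{thm:rw}). Exponential comparison of this kind is standard for Hamiltonians of quadratic growth. We use it to compare the walks in two different surfaces. The cost of the comparison depends only on the difference of the heights, and not on the duration of the walk.

\subsubsection{A bootstrap}
Suppose that the walk is delocalized up to time $n$. A John--Nirenberg argument then gives exponential concentration of the height at scale $\epsilon$. We may therefore \emph{restart} the surface from the flat state, at a cost $O(\epsilon)$ for each restart. Restarts make the environments in disjoint time windows independent. With $N$ restarts per scale, for a large constant $N$, we show that the restarted walk is nearly diffusive at every scale.

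\subsubsection{Removing the restarts}
A single comparison returns us to the original walk, but it loses a fixed power. We obtain $\max_yP_{s,t}(x,y)\lesssim(t-s)^{-c}$ for a small $c$, which is not summable. However, this weak bound holds with very high probability. That suffices for a second John--Nirenberg argument, which shows that at large scales each restart has a small cost with very high probability. The restarts can then be removed one window at a time, with almost no loss, and we recover delocalization up to time $n+1$.

The induction on scales is in the spirit of the renormalization of random walks in random environments~\cite{BrKu,SZ}. The link between bounded mean oscillation and reverse H\"older inequalities is classical~\cite{Garsia,Kazamaki}.

\subsection{Related questions}
We do not prove that the rescaled surface converges to the EW equation, and we do not remove the error $\theta$ in Theorem~\ref{thm:exponents} at fixed $\epsilon$. Both would require showing that the errors in our induction vanish with the scale. Uniqueness of the stationary distribution, up to vertical shifts, is also left open, as are unbounded noise and Poisson update times. Convexity is used in an essential way in Section~\ref{sec:consequences}, so the anisotropic class, where $\nabla^2H$ is indefinite, needs a further idea.

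\section{A random walk representation of the growth process}\label{sec:rw}
We write $\|\cdot\|_p$ for the $L^p$ norm with respect to the noise, and $\bar h_t=\E h_t(0)$. Probability measures on $\Z^d$ will have finite support. For such a measure $\nu$ and for $\beta>0$, let
\[
S^\nu_\beta(w)=\beta^{-1}\log\nu(e^{\beta w})\,.
\]
This quantity is non-decreasing in $w$ and in $\beta$, commutes with adding constants, and is at least $\nu(w)$. By Cauchy--Schwarz,
\begin{equation}\label{eq:CS}
S_\beta^\nu(w+F)\le S_{2\beta}^\nu(w)+S_{2\beta}^\nu(F)\,.
\end{equation}

\subsection{Formal definition of the walk}
For $s\le t$ and $g:\Z^d\to\R$, let $\Phi_{s,t}g$ be the state at time $t$ of~\eqref{eq:model} started from $g$ at time $s$. The map $\Phi_{s,t}$ depends only on $\xi_{s+1},\dots,\xi_t$. It is monotone and commutes with adding constants, so it does not expand the supremum norm. Put $h^g_t=\Phi_{0,t}g$.

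\begin{definition}\label{def:walk}
Fix the noise, times $s\le t$, and $g$. The \emph{backwards walk} starts from $x$ at time $t$. If it is at $z$ at time $u>s$, then it moves to $z+a$ at time $u-1$ with probability
\[
\pi_a\big((\Phi_{s,u-1}g\,(z+b))_{b\in\cA}\big)\,.
\]
Let $D^g_{s,t}(x,\cdot)$ be the law of its position at time $s$. We single out two cases:
\[
P^g_{s,t}=D^{h^g_s}_{s,t}\quad\mbox{(the \emph{true kernel})}\,,\qquad K_{s,t}=D^0_{s,t}\quad\mbox{(the \emph{restarted kernel})}\,.
\]
\end{definition}

All these laws are supported on $\B(x,t-s)$. The Markov property gives $P^g_{s,t}=P^g_{u,t}P^g_{s,u}$ for $s\le u\le t$. Restarted kernels of disjoint time windows are independent, and $K_{s,t}$ is independent of $h_s$ and has the law of $K_{0,t-s}$.

\subsection{The representation}
\begin{definition}\label{def:sandwich}
Let $\Psi$ be a $C^1$ function of finitely many heights whose gradient $\Psi'(g)$ is a probability measure for every $g$. For $\beta\ge1$, call $\Psi$ \emph{$\beta$-sandwiched} if for all $g$ and $w$,
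\begin{equation}\label{eq:sandwich}
S_{1/\beta}^{\Psi'(g)}(w)\le\Psi(g+w)-\Psi(g)\le S_\beta^{\Psi'(g)}(w)\,.
\end{equation}
Call $\Psi$ \emph{regular} if it is $2\Lambda$-sandwiched, and set $\rho(\Psi)=\max_y\Psi'(0)(y)$.
\end{definition}

The evaluation $g\mapsto g(x)$ is regular. So is $S^\nu_\beta$ for $1/(2\Lambda)\le\beta\le2\Lambda$, and its gradient at $0$ is $\nu$.

\begin{theorem}\label{thm:rw}
For every realization of the noise, $g\mapsto\Phi_{s,t}g(x)$ is $\Lambda$-sandwiched with gradient $D^g_{s,t}(x,\cdot)$. If $\Psi$ is regular, then $\Psi\circ\Phi_{s,t}$ is regular with gradient $\Psi'(\Phi_{s,t}g)D^g_{s,t}$.
\end{theorem}

In particular, $P^0_{s,t}$ is the response $P_{s,t}$ of Theorem~\ref{thm:exponents}.

\begin{proof}
We first show that $\phi$ is $\Lambda$-sandwiched. For $\beta>0$ and $f\in(0,\infty)^\cA$, put $G(f)=\exp(\beta\phi(\beta^{-1}\log f))$. With $u=\beta^{-1}\log f$ and $b\in\R^\cA$, differentiating gives
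\begin{align*}
\frac{d}{d\tau}G(f(1+\tau b))\Big|_{\tau=0}&=G(f)\,\pi(u)(b)\,,\\
\frac{d^2}{d\tau^2}G(f(1+\tau b))\Big|_{\tau=0}&=G(f)\big(\beta^{-1}\nabla^2\phi(u)[b,b]-\var_{\pi(u)}(b)\big)\,.
\end{align*}
By Assumption~\ref{ass}(iii), $G$ is concave for $\beta=\Lambda$ and convex for $\beta=1/\Lambda$. Comparing $G(fe^{\beta w})$ with the tangent plane at $f$, whose value there is $G(f)\,\pi(u)(e^{\beta w})$, gives~\eqref{eq:sandwich}.

Next, suppose that $\Psi$ and all coordinates $\Theta_x$ of a map $\Theta$ are $\beta$-sandwiched. Let $\mu=\Psi'(\Theta g)$ and $D(x,\cdot)=\Theta_x'(g)$. Then
\[
\Psi(\Theta(g+w))-\Psi(\Theta g)\le S^\mu_\beta\big(x\mapsto S_\beta^{D(x,\cdot)}(w)\big)=S_\beta^{\mu D}(w)\,,
\]
and the lower bound follows in the same way. By the chain rule, $\mu D$ is the gradient of $\Psi\circ\Theta$ at $g$. Adding the noise does not affect~\eqref{eq:sandwich}, so both claims follow by induction on $t-s$.
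\end{proof}

\section{Consequences of the random walk representation}\label{sec:consequences}
In this section we compare the walks in different surfaces, and then estimate the influence of a single noise variable. Set
\[
r=8\Lambda^2\,.
\]

\subsection{Comparing two walks}
For probability measures $\mu,\nu$ and $\Delta\ge0$,\[
\mbox{we write }\mu\prec_\Delta\nu\quad\mbox{if}\quad\mu(f)\le e^\Delta\,\nu(f^r)^{1/r}\mbox{ for all }f\ge0\,.
\]

\begin{lemma}\label{lem:prec}
\begin{enumerate}[(a)]
\item If $1\le\beta\le2\Lambda$ and $S^\mu_{1/\beta}(F)\le S^\nu_{2\beta}(F)+\Delta$ for all $F$, then $\mu\prec_\Delta\nu$.
\item If $\mu\prec_\Delta\nu$, then $\|\mu-\nu\|_\tv\le(r\Delta/2)^{1/2}$, and for all $f\ge0$,
\[
\mu(f)\le\nu(f)+(r\Delta/2)^{1/4}e^{\Delta/2}\,\nu(f^{2r})^{1/(2r)}\,.
\]
\item If $\mu,\nu,\Delta$ are random and $\mu\prec_\Delta\nu$, then $\E\mu\prec_{\log\|e^\Delta\|_2}\E\nu$.
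\end{enumerate}
\end{lemma}

\begin{proof}
For (a), taking $F=\beta\log f$ with $f>0$ gives $\mu(f)\le e^{\Delta/\beta}\nu(f^{2\beta^2})^{1/(2\beta^2)}$, and $2\beta^2\le r$.

For (b), let $0\le F\le1$ and $\tau>0$. Jensen's inequality and Hoeffding's lemma give
\[
\tau\mu(F)\le\log\mu(e^{\tau F})\le\Delta+r^{-1}\log\nu(e^{r\tau F})\le\Delta+\tau\nu(F)+r\tau^2/8\,.
\]
Optimizing over $\tau$ proves the first claim. The measure $(\mu-\nu)_+$ is dominated by $\mu$ and has mass $\|\mu-\nu\|_\tv$. Hence $\mu(f)-\nu(f)\le\|\mu-\nu\|_\tv^{1/2}\mu(f^2)^{1/2}$, which gives the second claim.

Part (c) follows from Cauchy--Schwarz and $r\ge2$.
\end{proof}

\begin{proposition}\label{prop:one-restart}
Let $\Psi$ be $\beta$-sandwiched with $\beta\le2\Lambda$, and let $\nu=\Psi'(0)$. For every $w$,
\[
\Psi'(w)\prec_\Delta\nu\qquad\mbox{with}\qquad\Delta=S^\nu_{2\beta}(w)-S^\nu_{1/\beta}(w)\,.
\]
Moreover, $e^{p\Delta}\le\nu(e^{2p|w-c|})$ for every $p\ge4\Lambda$ and every constant $c$.
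\end{proposition}

\begin{proof}
Let $\mu=\Psi'(w)$. Applying~\eqref{eq:sandwich} once at $w$ and twice at $0$, and then~\eqref{eq:CS},
\[
S^\mu_{1/\beta}(F)\le\Psi(w+F)-\Psi(w)\le S^\nu_\beta(w+F)-S^\nu_{1/\beta}(w)\le S^\nu_{2\beta}(F)+\Delta\,.
\]
Now use Lemma~\ref{lem:prec}(a). The last claim follows from
\begin{equation}\label{eq:Delta-moment}
\Delta\le S^\nu_p(w-c)-\nu(w-c)\le2S^\nu_{2p}(|w-c|)\,.\qedhere
\end{equation}
\end{proof}

The next result allows many restarts at once. It is important that the exponent $r$ does not grow with their number.

\begin{proposition}\label{prop:many-restarts}
Let $u_0<\dots<u_k$, and put $K_i=K_{u_{i-1},u_i}$ and $T_i=u_i-u_{i-1}$. For each $x$ there is a random $\Delta\ge0$ such that $K_{u_0,u_k}(x,\cdot)\prec_\Delta(K_k\cdots K_1)(x,\cdot)$ and
\[
\E e^{p\Delta}\le\prod_{i=1}^k\E e^{2p|h_{T_i}(0)-\bar h_{T_i}|}\qquad\mbox{for all }p\ge4\Lambda\,.
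\]
\end{proposition}

\begin{proof}
Let $\eta_i=\Phi_{u_{i-1},u_i}0$. By Theorem~\ref{thm:rw}, for every $g$,
\[
\eta_i+K_ig\le\Phi_{u_{i-1},u_i}g\le\eta_i+\Lambda^{-1}\log K_ie^{\Lambda g}\,.
\]
Let $\bK$ be the law of the chain $z_k=x$, $z_{i-1}\sim K_i(z_i,\cdot)$, and let $\nu$ be the law of $z_0$. Put $Y=\sum_i(\eta_i(z_i)-\bar h_{T_i})$ and $\mu=K_{u_0,u_k}(x,\cdot)$. Iterating the upper bound from $g=F$ and the lower bound from $g=0$, we get
\[
S^\mu_{1/\Lambda}(F)\le\Phi_{u_0,u_k}F(x)-\Phi_{u_0,u_k}0(x)\le S^\bK_\Lambda\big(Y+F(z_0)\big)-\bK(Y)\le S^\nu_{2\Lambda}(F)+\Delta\,,
\]
where $\Delta=S^\bK_{2\Lambda}(Y)-\bK(Y)$. Lemma~\ref{lem:prec}(a) gives the comparison.

As in~\eqref{eq:Delta-moment}, $e^{p\Delta}\le\bK(e^{2p|Y|})$. The pairs $(\eta_i,K_i)$ are independent, so
\[
\E e^{p\Delta}\le\sum_{z_0,\dots,z_{k-1}}\prod_{i=1}^k\E\big[K_i(z_i,z_{i-1})\,e^{2p|\eta_i(z_i)-\bar h_{T_i}|}\big]\,.
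\]
Summing over $z_0$, then $z_1$, and so on, and using translation invariance, gives the claim.
\end{proof}

\subsection{The influence of one noise variable}
\begin{lemma}\label{lem:influence}
Suppose that $4\Lambda\epsilon\le1$. Let $X$ be an average of finitely many variables $\Psi(h^g_t)$ with $\Psi$ regular, and let $\mu_s$ be the corresponding average of the measures $\Psi'(h^g_t)P^g_{s,t}$. Then
\[
\frac{\epsilon^2}{16}\var(\xi_1(0))\sum_{s=1}^t\sum_y\big(\E\mu_s(y)\big)^2\le\var X\le8\epsilon^2\sum_{s=1}^t\sum_y\E\big[\mu_s(y)^2\big]\,.
\]
\end{lemma}

\begin{proof}
Replace $\xi=\xi_s(y)$ by an independent copy $\xi'$, and let $X'$ be the new value of $X$. This adds $\epsilon(\xi'-\xi)\one_y$ to $h_s^g$. Apply~\eqref{eq:sandwich} to $\Psi\circ\Phi_{s,t}$, using $e^\tau-1\le2\tau$ and $1-e^{-\tau}\ge\tau/2$ on $[0,1]$. When $\xi'\ne\xi$, this gives
\[
\tfrac12\mu_s(y)\le\frac{X'-X}{\epsilon(\xi'-\xi)}\le2\mu_s(y)\,.
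\]
The upper bound now follows from the Efron--Stein inequality. Since $\xi'$ is independent of $(\xi,\mu_s)$,
\[
\cov(X,\xi)=\tfrac12\E[(X'-X)(\xi'-\xi)]\ge\tfrac\epsilon4\var(\xi)\,\E\mu_s(y)\,,
\]
and the lower bound follows from Bessel's inequality.
\end{proof}

\section{Concentration of the height}\label{sec:concentration}
We now set up the induction. Fix $\sigma\in(0,1/(8d)]$, and put
\[
\alpha=\frac d2-2d\sigma\ge\frac54\,,\qquad\kappa=\frac1{3dr^2}\,,\qquad q=\frac{8dr^2}{\sigma\kappa}\,.
\]
The inequality $\alpha\ge5/4$ is where we need $d\ge3$. Let $J^g_{s,t}(x)=\max_yP^g_{s,t}(x,y)$.

\begin{definition}
Given $M\ge1$, we say that $\cH(n)$ holds if
\[
\|J^g_{s,t}(x)\|_r\le M(1+t-s)^{-\alpha}
\]
for all $0\le s\le t\le n$, all $x$, and all deterministic $g$ with $\|g\|_\infty\le\sqrt\epsilon$.
\end{definition}

Clearly $\cH(0)$ holds. The goal of Sections~\ref{sec:concentration}--\ref{sec:removing} is the following.

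\begin{proposition}\label{prop:induction}
There are $M$ and $\epsilon_0>0$, depending only on $d,\phi,\sigma$, such that if $\epsilon\le\epsilon_0$, then $\cH(n)$ implies $\cH(n+1)$ for every $n$.
\end{proposition}

\medskip\noindent\textbf{Conventions.}
Until the end of Section~\ref{sec:removing} we assume $\cH(n)$. An integer $N=N(d,\phi,\sigma)$ is fixed in Section~\ref{sec:restarted}. Then $M$ is chosen, and $\epsilon$ is chosen last. All statements are for $\epsilon$ sufficiently small in terms of $d,\phi,\sigma,M$. Constants $C$ depend only on $d,\phi,\sigma$, and \emph{not} on $M$, while constants $C_M$ may also depend on $M$. We write $o(1)$ for a quantity that tends to zero with $\epsilon$, uniformly in $n$.

\begin{proposition}\label{prop:concentration}
There is $L=L(d,\phi,M)$ such that for all $t\le n$:
\begin{enumerate}[(a)]
\item $\var\Psi(h^g_t)\le C_M\epsilon^2\rho(\Psi)^\kappa$ for all regular $\Psi$ and all $\|g\|_\infty\le\sqrt\epsilon$;
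\item $\E\exp(|h_t(0)-\bar h_t|/(L\epsilon))\le2$.
\end{enumerate}
\end{proposition}

Before the proof, we introduce a martingale that will be used twice. Let $X=\Psi(h_t)$ with $\Psi$ regular. For $0\le k\le t$, let $\cG_k$ be generated by the last $k$ layers $\xi_{t-k+1},\dots,\xi_t$, and put
\begin{equation}\label{eq:martingale}
X_k=\E[X\mid\cG_k]\,,\qquad\Psi_k=\Psi\circ\Phi_{t-k,t}\,.
\end{equation}
Changing one layer of noise changes $X$ by at most $2\epsilon$, so $|X_{k+1}-X_k|\le2\epsilon$. Also $X=\Psi_k(h_{t-k})$, where $\Psi_k$ is regular and $\cG_k$-measurable, and $h_{t-k}$ is independent of $\cG_k$. Therefore, if (a) holds up to time $t$, then
\begin{equation}\label{eq:cond-var}
\var(X\mid\cG_k)\le C_M\epsilon^2\rho(\Psi_k)^\kappa\qquad\mbox{for all }0\le k\le t\,.
\end{equation}

\begin{proof}[\textbf{\emph{Proof of Proposition~\ref{prop:concentration}}}]
We use induction on $t$, the case $t=0$ being trivial. The constant in (a) will not depend on $L$, so we may first determine $L$ from it and then assume that $8\Lambda L\epsilon\le1$.

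We have $\min u\le\phi(u)\le\max u$ and $\|h^g_t-h_t\|_\infty\le1$. So (b) at time $t-1$ gives
\[
\E e^{8\Lambda|h^g_t(x)-\bar h_{t-1}|}\le2(2d+1)e^{16\Lambda}\,.
\]
By Proposition~\ref{prop:one-restart} with $p=4\Lambda$, we get $\Psi'(h^g_t)\prec_\Delta\nu:=\Psi'(0)$ with $\|e^\Delta\|_2\le C$.

Let $\mu_s=\Psi'(h^g_t)P^g_{s,t}$, $k=t-s$ and $\rho=\rho(\Psi)$. Bounding each row of $P^g_{s,t}$ by its maximum, or else using that the walk makes only $k$ steps, we obtain
\begin{equation}\label{eq:two-bounds}
\max_y\mu_s(y)\le e^\Delta\min\Big\{\nu\big((J^g_{s,t})^r\big)^{1/r},\ (2k+1)^d\rho^{1/r}\Big\}\,.
\end{equation}
By Cauchy--Schwarz and $\cH(n)$,
\[
\E\max_y\mu_s(y)\le CM\min\big\{(1+k)^{-5/4},(1+k)^d\rho^{1/r}\big\}\le CM(1+k)^{-9/8}\rho^\kappa\,.
\]
In the last step we took a geometric mean with weight $1/(8d+10)$ on the second term. Since $\sum_y\mu_s(y)^2\le\max_y\mu_s(y)$, Lemma~\ref{lem:influence} gives (a) at time $t$.

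Now apply Lemma~\ref{lem:JN} to the martingale~\eqref{eq:martingale} for $X=h_t(0)$. By~\eqref{eq:cond-var} we may take $V=C_M\epsilon^2$ and $\delta=2\sqrt V$. With $b_*=2\sqrt V+2\epsilon$, we find that
\[
\P(|h_t(0)-\bar h_t|>mb_*)\le4^{-m}\qquad\mbox{for all integers }m\ge0\,.
\]
Hence $\E e^{|h_t(0)-\bar h_t|/b_*}\le16$, and Jensen's inequality gives (b) with $L=4b_*/\epsilon$.
\end{proof}

From now on we assume that $4qL\epsilon\le1$. By (b) and Jensen's inequality,
\begin{equation}\label{eq:exp-moment}
\E e^{p|h_t(0)-\bar h_t|}\le e^{pL\epsilon}\qquad\mbox{for }t\le n\mbox{ and }0\le p\le4q\,.
\end{equation}
Thus, in Proposition~\ref{prop:many-restarts} with all $T_i\le n$,
\begin{equation}\label{eq:cost}
\|e^\Delta\|_{2q}\le e^{2L\epsilon k}\,.
\end{equation}
The same bound holds with $k=1$ in Proposition~\ref{prop:one-restart}, if $w$ is independent of $\Psi$ and has the law of $h_t$ for some $t\le n$.

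\section{Decay of the restarted walk}\label{sec:restarted}
In this section we show that a product of restarted kernels, over windows of lengths $N,N^2,\dots$, decays almost like the heat kernel.

\subsection{Annealed estimates}
Let $Q_j=\E K_{0,N^j}(0,\cdot)$. This measure is invariant under the symmetries of the lattice. It is therefore centered, with covariance matrix $\ell_j^2I$ for some $\ell_j$. Note that $Q_0=\pi(0)$ and $0<\ell_0\le1$.

\begin{lemma}\label{lem:annealed}
There is $A=A(d,\phi)$ such that if $N$ is large in terms of $d$ and $\phi$, then for all $j$ with $N^j\le n$,
\begin{equation}\label{eq:tail}
Q_j\big(e^{|x|/(2\ell_j)}\big)\le A\,,
\end{equation}
and, if $j\ge1$,
\begin{equation}\label{eq:recursion}
\|Q_j-Q_{j-1}^{*N}\|_\tv=o(1)\,,\qquad\tfrac12\sqrt N\le\ell_j/\ell_{j-1}\le2\sqrt N\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $A=\max\{4e^{rd^2},e^{1/(2\ell_0)}\}$, so that~\eqref{eq:tail} holds for $j=0$. Assume that it holds for $j-1$. Divide $[0,N^j]$ into $N$ equal windows. Proposition~\ref{prop:many-restarts}, \eqref{eq:cost} and Lemma~\ref{lem:prec}(c) give
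\begin{equation}\label{eq:annealed-prec}
Q_j\prec_{2L\epsilon N}Q_{j-1}^{*N}\,.
\end{equation}
The first claim in~\eqref{eq:recursion} follows from Lemma~\ref{lem:prec}(b).

Let $Z$ have law $Q_{j-1}$. Each coordinate of $Z/\ell_{j-1}$ is centered with unit variance. By~\eqref{eq:tail}, there is $\tau_0=\tau_0(A)>0$ such that its moment generating function is at most $e^{\tau^2}$ for $|\tau|\le\tau_0$. Let $U$ be the sum of $N$ independent copies of $Z$, divided by $\sqrt N\ell_{j-1}$. If $N\ge(rd/\tau_0)^2$, then H\"older's inequality gives
\[
\E e^{r|U|}\le\E e^{rd|U_1|}\le2e^{r^2d^2}\,.
\]
For small $\epsilon$ we have $e^{2L\epsilon N}\le2$, so by~\eqref{eq:annealed-prec},
\begin{equation}\label{eq:tail-next}
Q_j\big(e^{|x|/(\sqrt N\ell_{j-1})}\big)\le4e^{rd^2}\le A\,.
\end{equation}
Thus, at scale $\sqrt N\ell_{j-1}$, both $Q_j$ and $Q_{j-1}^{*N}$ have bounded fourth moments. Their total-variation distance is $o(1)$, so Cauchy--Schwarz gives $\ell_j^2/(N\ell_{j-1}^2)=1+o(1)$. This proves the second claim in~\eqref{eq:recursion}, and then~\eqref{eq:tail-next} implies~\eqref{eq:tail}.
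\end{proof}

\subsection{Quenched estimates}
\begin{lemma}\label{lem:quenched}
Uniformly over $T\le n$, $x\in\Z^d$ and $f:\Z^d\to[0,1]$,
\[
\|K_{0,T}f(x)-\E K_{0,T}f(x)\|_q=o(1)\,.
\]
\end{lemma}

\begin{proof}
Let $g=\sqrt\epsilon f$. By Theorem~\ref{thm:rw} and Hoeffding's lemma,
\[
0\le h^g_T(x)-h_T(x)-\sqrt\epsilon\,K_{0,T}f(x)\le\Lambda\epsilon/8\,.
\]
Both heights have variance at most $C_M\epsilon^2$, by Proposition~\ref{prop:concentration}(a). Hence $\var K_{0,T}f(x)\le C_M\epsilon$. Since $K_{0,T}f(x)\in[0,1]$, the claim follows.
\end{proof}

To leave room for removing the restarts, we work with an enlarged, non-linear operator. For a kernel $K$ and $f\ge0$, define
\[
K^\sharp f=Kf+N^{-d/2}\,(Kf^{2r})^{1/(2r)}\,.
\]
This operator is monotone and positively homogeneous. Let
\[
W_j(x)=(1+|x|/\ell_j)^{-d-1}\,,\qquad\lambda=N^{-d/2+\sigma}\le N^{-5/4}\,.
\]

\begin{proposition}\label{prop:one-step}
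If $N$ is large in terms of $d,\phi,\sigma$, then for all $j\ge1$ with $N^j\le n$, and all $x$,
\[
\|K^\sharp_{0,N^j}W_{j-1}(x)\|_q\le\lambda W_j(x)\,.
\]
\end{proposition}

\begin{proof}
Write $K=K_{0,N^j}$, $W=W_{j-1}$ and $u=|x|/\ell_j$. Below, $C_0$ denotes constants that depend only on $d$ and $A$.

Suppose first that $u\le(\log N)^2$. By symmetry and~\eqref{eq:tail}, there is $\tau_1=\tau_1(d,A)>0$ such that the characteristic function $\chi$ of $Z/\ell_{j-1}$, with $Z\sim Q_{j-1}$, satisfies $|\chi(\zeta)|\le e^{-|\zeta|^2/4}$ for $|\zeta|\le\tau_1$. Esseen's inequality~\cite{Esseen} says that the probability that a random vector lies in any given unit cube is at most a constant, depending on $d$ and $\tau_1$, times the integral of the modulus of its characteristic function over $\{|\zeta|\le\tau_1\}$. Hence $Q_{j-1}^{*N}$ gives mass at most $C_0N^{-d/2}$ to every cube of side $\ell_{j-1}$. Summing over a tiling by such cubes,
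\[
\sum_zQ_{j-1}^{*N}(z)\,W(x+z)\le C_0N^{-d/2}\,.
\]
By~\eqref{eq:recursion}, Lemma~\ref{lem:quenched} and $W\le1$,
\[
\|K^\sharp W(x)\|_q\le C_0N^{-d/2}+o(1)+N^{-d/2}\le(C_0+2)N^{-d/2}\,.
\]
Since $W_j(x)\ge(1+(\log N)^2)^{-d-1}$, this is at most $\lambda W_j(x)$ for large $N$.

Now suppose that $u>(\log N)^2$. As $q\ge2r$, we have $K^\sharp W\le2(KW^q)^{1/q}$. Split according to whether the displacement of the walk exceeds $|x|/2$. By~\eqref{eq:tail} and~\eqref{eq:recursion},
\[
\|K^\sharp W(x)\|_q\le2\Big(\sum_zQ_j(z)W(x+z)^q\Big)^{1/q}\le2\Big(\frac4{u\sqrt N}\Big)^{d+1}+2Ae^{-u/(4q)}\,.
\]
For large $N$, the right-hand side is at most $N^{-d/2}(1+u)^{-d-1}\le\lambda W_j(x)$, uniformly over $u>(\log N)^2$.
\end{proof}

We fix such an $N$ from now on, taking it large enough that also $N^\sigma\ge2$.

\begin{corollary}\label{cor:product}
Let $0\le i<j$ with $N^j\le n$. Let $K_{i+1},\dots,K_j$ be the restarted kernels of consecutive windows of lengths $N^{i+1},\dots,N^j$. Then for all $x,y$,
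\[
\|K_j^\sharp\cdots K_{i+1}^\sharp\one_y(x)\|_q\le\lambda^{j-i}\,.
\]
\end{corollary}

\begin{proof}
Let $F\ge0$ be a random function independent of a random kernel $K$, and put $f(z)=\|F(z)\|_q$. Minkowski's inequality, applied conditionally on $K$, shows that for $1\le p\le q$ the conditional $L^q$ norm of $(KF^p)^{1/p}(x)$ is at most $(Kf^p)^{1/p}(x)$. Taking $p=1$ and $p=2r$ gives
\[
\|K^\sharp F(x)\|_q\le\|K^\sharp f(x)\|_q\,.
\]
Start from $\one_y\le W_i(\cdot-y)$ and apply Proposition~\ref{prop:one-step} once for each window. This gives the bound $\lambda^{j-i}W_j(x-y)\le\lambda^{j-i}$.
\end{proof}

\section{Removing the restarts}\label{sec:removing}
\subsection{A weak bound with high moments}
We first remove all the restarts at once. The resulting exponent $1/r$ is poor, but it holds in $L^q$, and $q$ is much larger than $r$.

\begin{lemma}\label{lem:weak}
For all $T\le n$, we have $\|\max_yK_{0,T}(x,y)\|_q\le C(1+T)^{-1/r}$.
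\end{lemma}

\begin{proof}
We may assume that $T\ge2N$. Let $j$ be maximal with $N^j\le T/2$. Place consecutive windows of lengths $N,\dots,N^j$ starting at time $0$. They end at some time $u\le T$. By the Markov property,
\[
\max_yK_{0,T}(x,y)\le\max_{z,y\in\B(x,T)}K_{0,u}(z,y)\,.
\]
By Proposition~\ref{prop:many-restarts}, $K_{0,u}(z,y)\le e^\Delta(K_j\cdots K_1)(z,y)^{1/r}$. For small $\epsilon$ we have $e^{2L\epsilon}\le N^{1/(8r)}$. Cauchy--Schwarz, \eqref{eq:cost} and Corollary~\ref{cor:product} then give
\[
\|K_{0,u}(z,y)\|_q\le e^{2L\epsilon j}\lambda^{j/r}\le N^{-9j/(8r)}\le CT^{-9/(8r)}\,.
\]
The maximum over $z$ and $y$ costs a factor $(3T)^{2d/q}\le CT^{1/(8r)}$.
\end{proof}

\subsection{Concentration of spread-out functionals}
\begin{proposition}\label{prop:spread}
For every regular $\Psi$ and every $t\le n$,
\[
\P\big(|\Psi(h_t)-\E\Psi(h_t)|>\epsilon^{1/4}\big)\le C\rho(\Psi)^{\kappa q/4}\,.
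\]
\end{proposition}

\begin{proof}
Let $\nu=\Psi'(0)$ and $\rho=\rho(\Psi)$, and recall $\Psi_k$ from~\eqref{eq:martingale}. By Theorem~\ref{thm:rw},
\[
\Psi_k'(0)=\Psi'(\Phi_{t-k,t}0)\,K_{t-k,t}\,.
\]
The field $\Phi_{t-k,t}0$ has the law of $h_k$. By Proposition~\ref{prop:one-restart} and~\eqref{eq:cost}, $\Psi'(\Phi_{t-k,t}0)\prec_\Delta\nu$ with $\|e^\Delta\|_q\le2$. As in~\eqref{eq:two-bounds}, with $J(x)=\max_yK_{t-k,t}(x,y)$,
\[
\rho(\Psi_k)\le e^\Delta\min\big\{\nu(J^r)^{1/r},\ (2k+1)^d\rho^{1/r}\big\}\,.
\]
Lemma~\ref{lem:weak} and the inequalities of Minkowski and Cauchy--Schwarz now give
\[
\|\rho(\Psi_k)\|_{q/2}\le C\min\big\{(1+k)^{-1/r},(1+k)^d\rho^{1/r}\big\}\le C(1+k)^{-1/(2r)}\rho^\kappa\,,
\]
where the geometric mean has weight $1/(2dr+2)$ on the second term. Since $q>4r$, Markov's inequality and a union bound over $k$ yield
\[
\P\Big(\max_{k\le t}\rho(\Psi_k)>\rho^{\kappa/2}\Big)\le C\rho^{\kappa q/4}\,.
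\]
Outside this event, all the conditional variances in~\eqref{eq:cond-var} are at most $V=C_M\epsilon^2\rho^{\kappa^2/2}$. Apply Lemma~\ref{lem:JN} with $\delta=\sqrt\epsilon$, $b=2\epsilon$ and $m=\lceil q/(2\kappa)\rceil$. For small $\epsilon$, we have $m(\delta+b)\le\epsilon^{1/4}$ and $(V/\delta^2)^m\le\rho^{\kappa q/4}$.
\end{proof}

We can now remove a single restart with almost no loss.

\begin{corollary}\label{cor:domination}
Let $u\le n$, $1\le T\le n$ and $x\in\Z^d$. With probability at least $1-CT^{-\kappa q/(4r)}$,
\begin{equation}\label{eq:domination}
P^g_{u,u+T}f(x)\le K^\sharp_{u,u+T}f(x)\qquad\mbox{for all }f\ge0\mbox{ and all }\|g\|_\infty\le\sqrt\epsilon\,.
\end{equation}
\end{corollary}

\begin{proof}
Condition on the noise after time $u$. This fixes $\nu=K_{u,u+T}(x,\cdot)$ and does not affect $h_u$. The functionals $\Psi_+=S^\nu_{2\Lambda}$ and $\Psi_-=S^\nu_{1/\Lambda}$ are regular, with $\rho(\Psi_\pm)=\max_y\nu(y)$. By Jensen's inequality and~\eqref{eq:exp-moment}, the conditional means of $\Psi_\pm(h_u)$ lie in $[\bar h_u,\bar h_u+L\epsilon]$.

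By Proposition~\ref{prop:spread} and Lemma~\ref{lem:weak}, both $\Psi_\pm(h_u)$ are within $\epsilon^{1/4}$ of their conditional means, except with probability
\[
C\,\E\big[\max_y\nu(y)^{\kappa q/4}\big]\le CT^{-\kappa q/(4r)}\,.
\]
In that case, since $\|h^g_u-h_u\|_\infty\le\sqrt\epsilon$,
\[
\Delta:=\Psi_+(h^g_u)-\Psi_-(h^g_u)\le2\epsilon^{1/4}+L\epsilon+2\sqrt\epsilon=o(1)\,.
\]
Proposition~\ref{prop:one-restart}, applied to $\Phi_{u,u+T}(\cdot)(x)$ with $\beta=\Lambda$, gives $P^g_{u,u+T}(x,\cdot)\prec_\Delta\nu$. For small $\epsilon$, the coefficient $(r\Delta/2)^{1/4}e^{\Delta/2}$ in Lemma~\ref{lem:prec}(b) is at most $N^{-d/2}$.
\end{proof}

\subsection{Closing the induction}
\begin{proof}[\textbf{\emph{Proof of Proposition~\ref{prop:induction}}}]
Let $0\le s\le t\le n+1$, $T=t-s$ and $\|g\|_\infty\le\sqrt\epsilon$. We will show that
\begin{equation}\label{eq:goal}
\|J^g_{s,t}(x)\|_r\le C(1+T)^{-\alpha}\,.
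\end{equation}
As $C$ does not depend on $M$, we may then take $M$ equal to this constant and choose $\epsilon_0$ accordingly. Since $J^g_{s,t}\le1$, we may assume that $T\ge2N$.

Let $j$ be maximal with $N^j\le T/2$, and let $i=\lfloor\sigma j\rfloor$. Place consecutive windows of lengths $N^{i+1},\dots,N^j$ starting at time $s$. They end at some time $u\le t$. Each of them starts no later than time $n$ and has length between $(T/2N)^\sigma$ and $n$.

Let $E$ be the event that~\eqref{eq:domination} holds in each window, at every point of $\B(x,T)$. Corollary~\ref{cor:domination} and the choice of $q$ give
\[
\P(E^c)\le CT^{d+1-\sigma\kappa q/(4r)}=CT^{d+1-2dr}\le CT^{-dr/2}\,.
\]
The walk from $(x,t)$ stays in $\B(x,T)$ until time $s$. So on $E$, applying~\eqref{eq:domination} in each window,
\[
J^g_{s,t}(x)\le\max_{z\in\B(x,t-u)}\ \max_{y\in\B(x,T)}P^g_{s,u}(z,y)\le\max_{z,y\in\B(x,T)}K_j^\sharp\cdots K_{i+1}^\sharp\one_y(z)\,.
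\]
By Corollary~\ref{cor:product}, and since $r\le q$ and $2d/q\le\sigma$,
\[
\|J^g_{s,t}(x)\|_r\le(3T)^{2d/q}\lambda^{j-i}+CT^{-d/2}\le CT^{\sigma-(d/2-\sigma)(1-\sigma)}\le CT^{-\alpha}\,.
\]
This proves~\eqref{eq:goal}.
\end{proof}

\section{Proofs of the main theorems}
By Proposition~\ref{prop:induction}, $\cH(n)$ holds for all $n$ when $\epsilon\le\epsilon_0(d,\phi,\sigma)$. All the estimates above therefore hold at all times, and $M$ and $L$ are now constants that depend only on $d,\phi,\sigma$.

\subsection{Bounded fluctuations}
\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:main}}}]
Take $\sigma=1/(8d)$. With $K=K_{s,s+t}$, Theorem~\ref{thm:rw} gives
\[
Kh_s\le h_{s+t}-\Phi_{s,s+t}0\le\Lambda^{-1}\log Ke^{\Lambda h_s}\,.
\]
Since $K$ is independent of $h_s$, taking expectations and using~\eqref{eq:exp-moment} yields
\[
\bar h_s+\bar h_t\le\bar h_{s+t}\le\bar h_s+\bar h_t+L\epsilon\,.
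\]
By Fekete's lemma, $v=\lim\bar h_t/t$ exists and $vt-L\epsilon\le\bar h_t\le vt$. Together with Proposition~\ref{prop:concentration}(b) and Jensen's inequality, this gives~\eqref{eq:main} with $C=3L$.

By~\eqref{eq:main}, the Ces\`aro averages of the laws of $h_t-vt$ are tight in the product topology. The update is local and continuous, so the chain is Feller and every limit point is stationary. Translation invariance and the exponential moment bound pass to the limit.
\end{proof}

\subsection{The scaling exponents}
\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:exponents}}}]
Take $\sigma=\min\{\theta/(10d),1/(8d)\}$.

We begin with (b). The first bound is contained in $\cH(n)$. For the second, use the base $N$ expansion of $T$ to divide $[s,t]$ into $m\le N(1+\log_NT)$ windows whose lengths are powers of $N$. Let $Q$ be the convolution of the corresponding measures $Q_j$. Propositions~\ref{prop:one-restart} and~\ref{prop:many-restarts}, \eqref{eq:cost} and Lemma~\ref{lem:prec}(c) give
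\[
\E P_{s,t}(0,\cdot)\prec_{2L\epsilon}\E K_{s,t}(0,\cdot)\prec_{2L\epsilon m}Q\,.
\]
By~\eqref{eq:recursion} and $N^\sigma\ge2$, we have $\ell_j\le T^{1/2+\sigma}$ whenever $N^j\le T$. So~\eqref{eq:tail} and a union bound give
\[
Q\big(|x|>T^{1/2+3\sigma}\big)\le mA\exp\big(-T^{2\sigma}/(2m)\big)\,.
\]
Since $m\le C(1+\log T)$, we conclude that
\begin{equation}\label{eq:true-tail}
\E\sum_{y\notin\B(0,T^{1/2+3\sigma})}P_{s,t}(0,y)\le Ce^{-T^\sigma}\,.
\end{equation}

For (a), let $X$ be the average of $h_t$ over $\B(0,R)$. For $0\le k<t$, let $\mu^{(k)}$ be the average of $P_{t-k,t}(x,\cdot)$ over $x\in\B(0,R)$, and put $R_k=(1+k)^{1/2+3\sigma}$. Consider
\[
\E\sum_yP_{t-k,t}(x,y)P_{t-k,t}(x',y)\,.
\]
This is always at most $M(1+k)^{-\alpha}$, and it vanishes if $\|x-x'\|_\infty>2k$. If $\|x-x'\|_\infty>2R_k$, then each $y$ is at distance more than $R_k$ from $x$ or from $x'$, so by~\eqref{eq:true-tail} the expression is at most $Ce^{-k^\sigma}$. Averaging over $x$ and $x'$,
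\[
\E\sum_y\mu^{(k)}(y)^2\le C\min\{1,(R_k/R)^d\}(1+k)^{-\alpha}+CR^{-d}(1+k)^de^{-k^\sigma}\,.
\]
The terms with $k\le R^2$ sum to at most $CR^{2-d+10d\sigma}$, and the others to at most $CR^{2-d+4d\sigma}$. Lemma~\ref{lem:influence} gives the upper bound.

For the lower bound, consider the $k\ge0$ with $R_k\le R$. There are at least $\frac12R^{2-12\sigma}$ of them, and they satisfy $k<R^2\le t$. For each one, $\E\mu^{(k)}$ gives mass at least $1/2$ to $\B(0,CR)$. This follows from~\eqref{eq:true-tail} when $k$ exceeds a constant, and from the finite speed of the walk otherwise. By Cauchy--Schwarz, $\sum_y(\E\mu^{(k)}(y))^2\ge R^{-d}/C$. Lemma~\ref{lem:influence} now gives
\[
\var X\ge c\,\epsilon^2\var(\xi_1(0))\,R^{2-d-12\sigma}\,,
\]
and $12\sigma\le\theta$.
\end{proof}

\appendix
\section{A standard estimate for martingales}
We used the following form of the John--Nirenberg inequality (cf.~\cite{Garsia}).

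\begin{lemma}\label{lem:JN}
Let $(X_k)_{0\le k\le t}$ be a martingale for a filtration $(\cG_k)$ with $|X_{k+1}-X_k|\le b$, and let $V_k=\var(X_t\mid\cG_k)$. For all $\delta,V>0$ and all integers $m\ge1$,
\[
\P\Big(|X_t-X_0|>m(\delta+b),\ \max_kV_k\le V\Big)\le(V/\delta^2)^m\,.
\]
\end{lemma}

\begin{proof}
Let $\tau_0=0$, and let $\tau_{i+1}$ be the first $k>\tau_i$ with $|X_k-X_{\tau_i}|>\delta$, or $\infty$ if there is none. Let $E_i$ be the event that $\tau_i<\infty$ and $V_{\tau_l}\le V$ for all $l<i$. On $E_i\cap\{V_{\tau_i}\le V\}$, which is $\cG_{\tau_i}$-measurable, Kolmogorov's maximal inequality gives $\P(\tau_{i+1}<\infty\mid\cG_{\tau_i})\le V/\delta^2$. Hence $\P(E_m)\le(V/\delta^2)^m$. Finally, $|X_{\tau_{i+1}}-X_{\tau_i}|\le\delta+b$ whenever $\tau_{i+1}<\infty$, so the event in the statement is contained in $E_m$.
\end{proof}

\end{document}
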